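\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\vp}{\varpi}

\begin{document}

\title{Complex hyperbolic threefolds which are not of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complex hyperbolic manifold of finite volume and dimension three need not be of general type. More precisely, we construct infinitely many torsion-free arithmetic lattices in $\PU(3,1)$ whose ball quotients have Kodaira dimension two. Their toroidal compactifications are elliptic fibrations over abelian surfaces, and are smooth apart from finitely many terminal points on the boundary.
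\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A complex hyperbolic manifold of finite volume is a quotient $U=\Gamma\backslash\B^n$ of the unit ball by a torsion-free lattice $\Gamma\subset\PU(n,1)$. A compact one has ample canonical bundle. A non-compact one has a projective toroidal compactification $X=U\cup D$, constructed by Ash-Mumford-Rapoport-Tai \cite{AMRT} for arithmetic lattices and by Mok \cite{Mok} in general. The divisor $K_X+D$ is always big, and Mumford \cite{Mum} and Tai \cite{AMRT} proved that arithmetic quotients of sufficiently high level are of general type. Throughout, the Kodaira dimension of $U$ means that of a smooth projective model of $U$.

In low dimensions $U$ itself may fail to be of general type. Punctured rational and elliptic curves give examples in dimension one. In 1984, Hirzebruch \cite{Hir} found infinitely many complex hyperbolic surfaces birational to an abelian surface. Later, Di Cerbo-Stover \cite{DS} found examples birational to bielliptic surfaces.

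In higher dimensions, the known results point in the opposite direction. They concern the case in which $X$ has no orbifold points, as happens when all parabolic elements are unipotent. Di Cerbo-Di Cerbo \cite{DD} raised the problem of generalizing Hirzebruch's examples. They proved in the unipotent case that, for $n\geqslant3$, the class $K_X+(1-\beta)D$ is ample for all $\beta\in(0,1)$, so that $K_X$ is nef. Then Bakker-Tsimerman \cite{BT} proved that $K_X$ is big for $n\geqslant4$ and ample for $n\geqslant6$. Recently, Memariansorkhabi-Yeung \cite{MY} showed for neat lattices that $K_X$ is ample for $n\geqslant4$, and that it need not be ample for $n=3$.

For lattices with torsion there are many three-dimensional quotients which are not of general type, such as the rational ones of Deligne-Mostow \cite{DM} and the Calabi-Yau ones of Freitag-Salvati Manni \cite{FS}. These are orbifolds. The question for manifolds has remained: \emph{is every complex hyperbolic manifold of finite volume and dimension at least three of general type?} To our knowledge, no exception was known. We answer this question in the negative.

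\begin{thm}\label{main}
There are torsion-free arithmetic lattices $\Gamma_k\subset\PU(3,1)$, $k\geqslant1$, with covolume tending to infinity, such that $U=\Gamma_k\backslash\B^3$ has Kodaira dimension two. The toroidal compactification $X=U\cup D$ has the following properties.
\begin{itemize}
\item $X$ is smooth except at finitely many points of $D$, which are terminal singularities of type $\frac12(1,1,1)$;
\item $K_X$ is not nef, and $K_X^3<0$;
\item For $\beta>0$, the class $K_X+(1-\beta)D$ is ample if and only if $\beta<\frac45$, and it is big if and only if $\beta<1$;
\item There is a surjective morphism $f:X\to A$ to an abelian surface whose general fibre is an elliptic curve, and $f$ is not isotrivial.
\end{itemize}
\end{thm}

The class $K_X+(1-\beta)D$ is that of a K\"ahler-Einstein metric with cone angle $2\pi\beta$ along $D$, and the complex hyperbolic metric corresponds to the limit $\beta\to0$ (see Biquard-Guenancia \cite{BG}). Thus in our examples this class leaves the ample cone before the angle reaches $2\pi$.

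The difficulty in constructing such examples comes from two competing requirements. One naturally starts from a ball quotient orbifold with a rational underlying variety and passes to a cover which is a manifold. The cover has to ramify along every mirror. The usual way to remove torsion, by a principal congruence subgroup, also makes it ramify along every boundary component. Each ramification adds positivity to the canonical class. To keep this class small, the subgroup has to contain short vertical translations, but products of short vertical translations at nearby cusps tend to have finite order.

We resolve this by treating the cusps unequally. We start from the Deligne-Mostow orbifold with weights $(\frac14,\frac14,\frac14,\frac14,\frac14,\frac34)$, which is $\PP^3$ minus five points, with ten planes of order two. A general line through one of the five points meets four other planes. It therefore lifts to elliptic curves in every manifold cover which is unramified along the boundary divisor over that point. The main step is to prove that such a cover exists. For this we pass to a smaller Hermitian lattice, on which the vertical translations in question become congruent to the identity modulo $2$. Torsion is then detected by idempotent matrices over $\mathbb F_2$, and a calculation with $2\times2$ matrices excludes it. The torsion test is a variant of Minkowski's lemma. Fibrations obtained by forgetting a point were used earlier in connection with Livn\'e's surfaces, see \cite{Liv,DM2}, and by Deraux \cite{Der}.

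The construction also gives an example defined by explicit congruences.

\begin{cor}\label{cong}
Let $M=\Z[i]^4$ carry the Hermitian form with Gram matrix
\begin{equation}\label{gram}
\begin{pmatrix}0&i\\-i&0\end{pmatrix}\oplus\begin{pmatrix}2&-1-i\\-1+i&2\end{pmatrix}.
\end{equation}
Let $\Theta$ be the group of isometries $1+2N$ of $M$, where $N$ is a matrix over $\Z[i]$ such that, modulo $1+i$, the last two columns of $N$ vanish and $N_{11}\equiv N_{21}\equiv N_{22}$. Then $\Theta$ acts freely on $\B^3$, and the manifold $\Theta\backslash\B^3$ has finite volume and is not of general type.
\end{cor}

Dimitrov-Ramakrishnan \cite{DR} proved that various arithmetic ball quotients have only finitely many rational points over each number field. Our manifolds behave like Hirzebruch's surfaces instead.

\begin{cor}\label{dense}
For $U$ and $X$ as in Theorem \ref{main}, the Kobayashi pseudodistance of $X$ vanishes identically, and $U$ has a model over a number field on which the rational points are Zariski dense.
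\end{cor}

We stress that the lattices $\Gamma_k$ contain parabolic elements with rotational part $-1$, and these produce the singular points of $X$. Theorem \ref{main} shows that the nefness theorem of \cite{DD} fails for torsion-free lattices, even if $X$ has only the mildest singularities. It does not decide whether a three-dimensional toroidal compactification \emph{without} orbifold points is always of general type. That case, which the published version of \cite{BT} does not cover, is not settled here.

Here is the plan of the paper. Section \ref{Pre} describes the Deligne-Mostow orbifold and its compactification. In section \ref{Tor} we construct the congruence subgroup and prove that it is torsion-free. In section \ref{Ram} we define the lattices $\Gamma_k$ and determine the ramification and the singularities of their compactifications. The Kodaira dimension is computed in section \ref{Kod}. The last section treats the elliptic fibration and the rational points.

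\section{Preliminaries}\label{Pre}

This section collects the facts we use on toroidal compactifications and on the Deligne-Mostow uniformization, and then identifies the compactification of the orbifold.

We regard $\B^3$ as the set of negative lines in a Hermitian space of signature $(3,1)$. Let $\Gamma$ be a non-uniform arithmetic lattice, and let $\C u$ be the isotropic line of a cusp, with stabilizer $\Gamma_u$. If $\gamma u=\varepsilon u$, the \emph{rotational part} of $\gamma$ is the map induced by $\varepsilon^{-1}\gamma$ on the positive definite space $u^\perp/\C u$. Let $Z_u\subset\Gamma_u$ be the infinite cyclic group of vertical translations. The following facts on the toroidal compactification $X_\Gamma$ can be found in \cite{AMRT,Mok} and \cite[\S2]{BT}.
\begin{itemize}
\item Near the cusp, $X_\Gamma$ is the quotient by $\Gamma_u/Z_u$ of a neighbourhood of $\C^2\times\{0\}$ in the line bundle $\C^2\times\C\to\C^2$. The action is linear on the fibres. On $\C^2$ it is by affine isometries, whose linear parts are the rotational parts.
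\item If $\Gamma'\subset\Gamma$ is normal of finite index, then $X_\Gamma=X_{\Gamma'}/(\Gamma/\Gamma')$.
\item One can choose such a $\Gamma'$ torsion-free and with trivial rotational parts. Then $X_{\Gamma'}$ is smooth and projective, and its boundary is a disjoint union of abelian surfaces with anti-ample normal bundles.
\end{itemize}

Let $P\cong\PP^3$ be the projective space of $\C^5/\C(1,1,1,1,1)$, with coordinates $x_1,\dots,x_5$. Let $\Delta_{ab}$ be the plane $x_a=x_b$, and let $p_a$ be the point at which all $x_b$ with $b\neq a$ coincide. The five points $p_a$ are in general position. Each of them lies on six of the ten planes, and each line $\overline{p_ap_b}$ lies on three. Put
\[
P^\circ=P\setminus\{p_1,\dots,p_5\},\qquad P^{\reg}=P\setminus\bigcup\Delta_{ab}.
\]
The group $\pi_1(P^{\reg})$ is the pure braid group on five strands modulo its centre.

Write $\vp=1+i$. Let $\Lambda$ be the free $\Z[i]$-module on $r_1,\dots,r_4$, with the Hermitian form, linear in the first variable, given by
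\begin{equation}\label{form}
\langle r_a,r_a\rangle=2,\qquad\langle r_a,r_{a+1}\rangle=-\vp,\qquad\langle r_a,r_b\rangle=0\quad\text{if }|a-b|>1.
\end{equation}
It has signature $(3,1)$ and takes values in $\vp\Z[i]$. The complex reflections $\sigma_a(x)=x-\frac\vp2\langle x,r_a\rangle r_a$ satisfy
\begin{equation}\label{burau}
\sigma_ar_{a-1}=r_{a-1}+ir_a,\qquad\sigma_ar_a=-ir_a,\qquad\sigma_ar_{a+1}=r_{a+1}+r_a,
\end{equation}
and $\sigma_a$ fixes the other basis vectors. This is the reduced Burau representation of the braid group at the parameter $i$. Let $\widetilde\Gamma_0\subset\mathrm U(\Lambda)$ be the image of the pure braid group, and let $\Gamma_0\subset\PU(3,1)$ be its projectivization.

\begin{thm}[Deligne-Mostow \cite{DM}, see also \cite{CHL,McM}]\label{DMthm}
The group $\Gamma_0$ is a lattice, and $\Gamma_0\backslash\B^3\cong P^\circ$. Over $P^{\reg}$, the map $\B^3\to P^\circ$ is the unramified covering defined by $\pi_1(P^{\reg})\to\Gamma_0$. It has ramification index two along every $\Delta_{ab}$.
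\end{thm}

This is the case of weight $\frac14$ at $x_1,\dots,x_5$ and $\frac34$ at infinity. The identification of the monodromy with the Burau representation is in \cite{McM}. Depending on conventions, the parameter is $i$ or $-i$. Changing the sign replaces all matrices by their complex conjugates and affects none of our statements. The lattice $\Gamma_0$ is arithmetic, since $\widetilde\Gamma_0\subset\mathrm U(\Lambda)$. Its cusps correspond to the five ends of $P^\circ$.

We use the following standard fact twice.

\begin{lem}\label{orb}
Let $Z\to W$ be a branched covering of complex manifolds, with $Z$ simply connected. Suppose that it is unramified outside a hypersurface $R\subset W$, and has index two along every divisor over $R$. Then it is Galois over $W\setminus R$, and its group is the quotient of $\pi_1(W\setminus R)$ by the normal closure of the squares of the meridians of $R$.
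\end{lem}

\begin{proof}
Every conjugate of the square of a meridian lifts to a closed loop. Conversely, since $Z$ is simply connected, such lifts generate the fundamental group of the preimage of $W\setminus R$.
\end{proof}

Let $Y\to P$ be the blow-up of the five points, with exceptional divisors $E_1,\dots,E_5$. We write $\widetilde\Delta_{ab}$ for the strict transform of $\Delta_{ab}$, and $H$ for the pull-back of the hyperplane class.

\begin{pro}\label{blow}
The toroidal compactification of $\Gamma_0\backslash\B^3=P^\circ$ is $Y$.
\end{pro}

\begin{proof}
Choose a normal subgroup $\Gamma'\subset\Gamma_0$ as above, with smooth compactification $X'$ and boundary $D'=\sum D'_l$. Put $\Delta=\frac12\sum\Delta_{ab}$. The finite map $X'\setminus D'\to P^\circ$ sends ends to ends. It therefore extends to a morphism $q:X'\to P$ which contracts each $D'_l$ to one of the points $p_a$. By the Hurwitz formula,
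\[
K_{X'}+D'-q^*(K_P+\Delta)=\sum b_lD'_l
\]
for some rational numbers $b_l$. The left side is numerically trivial on the abelian surface $D'_l$, whose normal bundle is anti-ample. Hence all $b_l$ vanish.

Let $F_a$ be the boundary divisor of $X_{\Gamma_0}=X'/(\Gamma_0/\Gamma')$ over $p_a$. By the ramification formula \cite[Proposition 5.20]{KM}, $F_a$ has log discrepancy zero with respect to $(P,\Delta)$.

Blowing up $Y$ along the ten lines $\overline{p_ap_b}$ gives a log resolution of $(P,\Delta)$. On it, the log discrepancies are $\frac12$ for the planes, $2-\frac32=\frac12$ for the lines, and $3-\frac62=0$ for the $E_a$. The $E_a$ are pairwise disjoint, so they are the only divisors over $P$ of log discrepancy zero. Thus $F_a$ and $E_a$ define the same valuation, and $X_{\Gamma_0}$ and $Y$ are isomorphic in codimension one. Since $-\sum F_a$ and $-\sum E_a$ are both ample over $P$, the two varieties are isomorphic.
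\end{proof}

\begin{rem}\label{index}
It follows that every normal subgroup $\Gamma\subset\Gamma_0$ of finite index gives a finite Galois morphism $X_\Gamma\to Y$, unramified outside the divisors $\widetilde\Delta_{ab}$ and $E_a$. The ramification index along each of them is the order of its meridian in $\Gamma_0/\Gamma$. The meridian of $E_a$ is the full twist of the four points other than $x_a$.
\end{rem}

\section{A torsion-free congruence subgroup}\label{Tor}

The aim of this section is to find a torsion-free normal subgroup of finite index in $\Gamma_0$ which contains the meridian of $E_5$. We begin by computing the meridians.

For an isotropic vector $u$, let $T_u(x)=x-i\langle x,u\rangle u$. Put
\[
v=r_1+\vp r_2+ir_3,\qquad w=r_2+\vp r_3+ir_4.
\]
By \eqref{form}, $v$ is orthogonal to $r_1,r_2,r_3$, and $w$ is orthogonal to $r_2,r_3,r_4$. In particular both are isotropic. Moreover $\langle r_4,v\rangle=\vp$ and $\langle v,w\rangle=-\vp$.

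\begin{lem}\label{twist}
We have $(\sigma_1\sigma_2\sigma_3)^4=T_v$ and $(\sigma_2\sigma_3\sigma_4)^4=T_w$.
\end{lem}

\begin{proof}
Let $c=\sigma_1\sigma_2\sigma_3$ and $s=r_1+r_2+r_3$. By \eqref{burau},
\[
cr_1=ir_2,\qquad cr_2=ir_3,\qquad cr_3=-is,\qquad cr_4=r_4+s.
\]
Thus $c$ permutes $s,-ir_1,r_2,ir_3$ cyclically. So $c^4$ fixes $r_1,r_2,r_3$, and
\[
c^4r_4=r_4+s-ir_1+r_2+ir_3=r_4+(1-i)v=T_v(r_4).
\]
This is the first identity. The element $\sigma_1\sigma_2\sigma_3\sigma_4$ conjugates $\sigma_a$ to $\sigma_{a+1}$ and sends $r_a$ to $ir_{a+1}$, for $a\leqslant3$. It sends $v$ to $iw$, and $T_{iw}=T_w$. This gives the second identity.
\end{proof}

Let $\mathcal G$ be the group generated by $\widetilde\Gamma_0$ and $\sigma_1,\sigma_2,\sigma_3$. It normalizes $\widetilde\Gamma_0$. By Remark \ref{index} and Lemma \ref{twist}, the meridian of $E_5$ is $T_v$, and the meridians of $E_1,\dots,E_4$ are conjugate to $T_w$ under $\mathcal G$. Consequently the cusps over $p_5$ lie in $\mathcal G\cdot\C v$, and all other cusps lie in $\mathcal G\cdot\C w$.

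The pure braid group is generated by conjugates of the $\sigma_a^2$, and $\sigma_a^2(x)=x-\langle x,r_a\rangle r_a$. Hence $\widetilde\Gamma_0$ acts trivially on $\Lambda/\vp\Lambda$. Since $\sigma_1,\sigma_2,\sigma_3$ fix $v$, the group $\mathcal G$ preserves the sublattice
\[
M=\Z[i]\,v+\vp\Lambda.
\]
The vectors $v,w,r_2,r_3$ form a basis of $\Lambda$, so a basis of $M$ is
\[
e_1=v,\qquad e_2=i\vp w,\qquad e_3=\vp r_2,\qquad e_4=\vp r_3.
\]
In this basis the form $\frac12\langle\cdot,\cdot\rangle$ has the Gram matrix \eqref{gram}. We have
\begin{equation}\label{TT}
T_ve_2=e_2-2e_1,\qquad T_we_1=e_1+e_2,
\end{equation}
and each of $T_v,T_w$ fixes the three remaining basis vectors.

Let $V=M/\vp M$, a vector space over $\mathbb F_2$, and denote reduction modulo $\vp$ by a bar. The reduction of the form \eqref{gram} has radical $V_0=\mathrm{span}(\bar e_3,\bar e_4)$. We write endomorphisms of $V/V_0$ in the basis $\bar e_1,\bar e_2$, and set
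\begin{equation}\label{W}
\mathcal W=\left\{\begin{pmatrix}0&0\\0&0\end{pmatrix},\ \begin{pmatrix}0&1\\0&0\end{pmatrix},\ \begin{pmatrix}1&1\\1&1\end{pmatrix},\ \begin{pmatrix}1&0\\1&1\end{pmatrix}\right\}.
\end{equation}
This is the linear subspace on which the $(1,1)$, $(2,1)$ and $(2,2)$ entries agree.

\begin{defi}
Let $\Theta$ be the set of all $\gamma=1+2N\in\mathrm U(M)$, with $N\in\mathrm{End}(M)$, such that $\bar N$ vanishes on $V_0$ and induces an element of $\mathcal W$ on $V/V_0$.
\end{defi}

The map $1+2N\mapsto\bar N$ is a homomorphism to the additive group $\mathrm{End}(V)$. Thus $\Theta$ is a subgroup of $\mathrm U(M)$ containing the principal congruence subgroup of level $2\vp$. It is the group in Corollary \ref{cong}.

\begin{lem}\label{normal}
The group $\mathcal G$ normalizes $\Theta$.
\end{lem}

\begin{proof}
The group $\mathcal G$ preserves $V_0$. It also preserves the image of $\vp\Lambda$ in $V$, which is $\mathrm{span}(\bar e_2,\bar e_3,\bar e_4)$. So on $V/V_0$ an element of $\mathcal G$ fixes $\bar e_2$, and it acts either trivially or by the last matrix in \eqref{W}. Conjugation by that matrix exchanges the second and third matrices in \eqref{W} and fixes the other two.
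\end{proof}

The next lemma is the form of Minkowski's argument that we need.

\begin{lem}\label{mink}
Let $\gamma=1+2N$ be an automorphism of prime order of a free $\Z[i]$-module of finite rank, with $N$ integral. Then $\bar N$ is a non-zero idempotent.
\end{lem}

\begin{proof}
Let $p$ be the order. Write $\gamma=1+\vp^aN'$ with $a\geqslant2$ and $\bar N'\neq0$. Then $\gamma^p\equiv1+p\vp^aN'$ modulo $\vp^{a+1}$, which forces $p=2$. Now $\gamma^2=1$ gives $N^2=-N$, so $\bar N$ is idempotent. If $\bar N=0$, then $N=\pm N^m$ is divisible by $\vp^m$ for every $m$, and $\gamma=1$. This is a contradiction.
\end{proof}

\begin{pro}\label{free}
The group $\Theta$ is torsion-free, and it maps injectively to $\PU(3,1)$.
\end{pro}

\begin{proof}
Suppose that $1+2N\in\Theta$ has prime order. By Lemma \ref{mink}, $\bar N$ is a non-zero idempotent. It induces an idempotent on $V/V_0$. The second and third matrices in \eqref{W} have square zero, and the square of the fourth is the identity. So the only idempotent in $\mathcal W$ is zero, and $\bar N(V)\subset V_0$. Since $\bar N$ vanishes on $V_0$, we get $\bar N=\bar N^2=0$, a contradiction.

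The scalars in $\mathrm U(M)$ are the units of $\Z[i]$, which have finite order. Hence $\Theta$ contains no scalar other than $1$.
\end{proof}

Let $\Gamma^\flat\subset\Gamma_0$ be the image of $\Theta\cap\widetilde\Gamma_0$. It is a torsion-free normal subgroup of finite index, and it is normalized by $\mathcal G$.

\begin{pro}\label{orders}
In $\Gamma_0/\Gamma^\flat$, the meridian of $E_5$ is trivial, and the meridians of $E_1,\dots,E_4$ have order four.
\end{pro}

\begin{proof}
By \eqref{TT}, $T_v=1+2N$, where the only non-zero entry of $N$ is $N_{12}=-1$. Thus $T_v\in\Theta$.

Suppose that $cT_w^m\in\Theta$ for a unit $c$. Applying this element to $e_3$ gives $c\equiv1$ modulo $2\vp$, so $c=1$. By \eqref{TT}, $m$ is even and $T_w^m=1+2N$, where all entries of $N$ vanish except possibly $N_{21}=m/2$. This lies in $\Theta$ exactly when $4$ divides $m$. The meridians of $E_1,\dots,E_4$ are conjugate to $T_w$ under $\mathcal G$, so the claim follows from Lemma \ref{normal}.
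\end{proof}

\begin{pro}\label{rot}
At a cusp over $p_5$, every element of $\Gamma^\flat$ fixing the cusp has trivial rotational part. At the other cusps the rotational parts are $\pm1$.
\end{pro}

\begin{proof}
By Lemma \ref{normal}, it suffices to consider $\gamma=1+2N\in\Theta$ with $\gamma u=\varepsilon u$, where $u=e_1$ or $u=e_2$. The number $\varepsilon$ is a unit congruent to $1$ modulo $2$, so $\varepsilon=\pm1$.

The lattice $M\cap u^\perp$ has the basis $u,e_3,e_4$, and $\gamma e_a\equiv e_a$ modulo $2\vp$ for $a=3,4$. Hence $\gamma$ induces an isometry of the positive definite lattice $(M\cap u^\perp)/\Z[i]u$ which is congruent to $1$ modulo $2\vp$. This isometry has finite order, so it is trivial by Lemma \ref{mink}. The rotational part of $\gamma$ is therefore $\varepsilon$.

If $u=e_1$ and $\varepsilon=-1$, then $N_{11}=-1$ and $N_{21}=0$. This contradicts the definition of $\Theta$.
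\end{proof}

\section{Ramification and singularities}\label{Ram}

We now shrink $\Gamma^\flat$ to an infinite family of lattices, without changing the ramification along the boundary.

Forgetting $x_5$ is the projection from $p_5$. It defines a morphism $\psi:Y\to\PP^2$ which restricts to an isomorphism on $E_5$. For $a<b\leqslant4$, the divisors $\widetilde\Delta_{ab}$ map to six lines, whose union we call $R$. For $j\leqslant4$, the divisor $E_j$ maps to a triple point $q_j$ of $R$. The four points $q_j$ are in general position.

Let $S$ be a boundary component of $X_{\Gamma^\flat}$ over $E_5$. By Proposition \ref{rot}, it is an abelian surface, say $S=\C^2/L$. The covering $X_{\Gamma^\flat}\to Y$ is unramified along $E_5$ by Proposition \ref{orders}. It has index two along each $\widetilde\Delta_{ab}$, because $\Gamma^\flat$ is torsion-free. The only branch divisors which meet $E_5$ are the $\widetilde\Delta_{ab}$ with $a<b\leqslant4$, and they meet it transversally along the six lines.

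It follows that $S\to E_5\cong\PP^2$ is a Galois covering, unramified outside $R$ and of index two along $R$. We apply Lemma \ref{orb} to $\C^2\to\PP^2$. The group
\[
\Pi=\pi_1(\PP^2\setminus R)\big/\langle\!\langle\,\text{squares of meridians}\,\rangle\!\rangle
\]
then contains $L\cong\Z^4$ as a normal subgroup of finite index.

The map $\psi:P^{\reg}\to\PP^2\setminus R$ is a fibre bundle with connected fibres. It sends a meridian of $\Delta_{ab}$ to a meridian of $R$ if $a<b\leqslant4$, and to the identity if $b=5$. By Theorem \ref{DMthm} and Lemma \ref{orb}, it induces a surjective homomorphism
\[
\rho:\Gamma_0\to\Pi.
\]

\begin{lem}\label{rho}
The meridian of $E_5$ lies in the kernel of $\rho$, and so do the fourth powers of the meridians of $E_1,\dots,E_4$.
\end{lem}

\begin{proof}
A meridian of $E_5$ can be chosen inside a fibre of $\psi$. This proves the first claim.

For $j\leqslant4$, a meridian of $E_j$ maps to a small loop $z$ around $q_j$ in a general line through $q_j$. The local fundamental group of the complement of three concurrent lines is generated by meridians $a,b,c$ with $abc=bca=cab=z$, and $z$ is central in it. In $\Pi$ we also have $a^2=b^2=c^2=1$, so
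\[
z^2=abc\cdot cab=(ab)^2.
\]
Conjugation by $a$ fixes the left side and inverts the right side. Hence $z^4=1$.
\end{proof}

\begin{defi}
For $k\geqslant1$, let $\Gamma_k=\Gamma^\flat\cap\rho^{-1}(kL)$.
\end{defi}

Each $\Gamma_k$ is a torsion-free normal subgroup of finite index in $\Gamma_0$, and
\begin{equation}\label{vol}
[\Gamma_0:\Gamma_k]\geqslant[\Pi:kL]\geqslant k^4.
\end{equation}
From now on we fix $k$. We write $X=U\cup D$ for the toroidal compactification of $U=\Gamma_k\backslash\B^3$, and $\varphi:X\to Y$ for the finite morphism of Remark \ref{index}. Proposition \ref{orders} and Lemma \ref{rho} give the following result.

\begin{pro}\label{ram}
The ramification index of $\varphi$ is $2$ along each $\widetilde\Delta_{ab}$, is $4$ along $E_1,\dots,E_4$, and is $1$ along $E_5$. There is no other branch divisor.
\end{pro}

\begin{pro}\label{sing}
The variety $X$ is smooth except at finitely many points over $E_1,\dots,E_4$, which are of type $\frac12(1,1,1)$. The boundary components over $E_5$ are abelian surfaces.
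\end{pro}

\begin{proof}
The open set $U$ is smooth because $\Gamma_k$ is torsion-free. Consider the stabilizer in $\Gamma_u/Z_u$ of a point $(z,0)$ in the chart at a cusp $u$. An element with trivial rotational part acts on $\C^2$ by a translation. If it fixes $z$, it is a vertical translation. So the stabilizer embeds in the group of rotational parts.

By Proposition \ref{rot}, the stabilizer is trivial over $E_5$, and the boundary component there is a quotient of $\C^2$ by a lattice of translations. Elsewhere the stabilizer has order at most two. A non-trivial element acts by $-1$ on the tangent space of $\C^2$ at $z$, and by $\pm1$ on the fibre $\{z\}\times\C$. The sign $+1$ would give a fixed point in the ball, which is impossible. So the singularity is of type $\frac12(1,1,1)$. Such points are isolated, hence finite in number.
\end{proof}

\begin{rem}\label{screw}
Singular points do occur. The group $\Gamma_k$ contains $\gamma=T_v\cdot T_wT_vT_w^{-1}$. By \eqref{TT}, this element sends $e_2$ to $-e_2$ and fixes $e_3$ and $e_4$, so its rotational part is $-1$.

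By the proofs of Lemma \ref{normal} and Proposition \ref{rot}, every element with rotational part $-1$ induces the last matrix in \eqref{W}. The condition $\bar N_{11}=0$ therefore defines a subgroup of index two in $\Gamma_k$ whose toroidal compactification is smooth. However, this double cover is ramified along the boundary component fixed by $T_wT_vT_w^{-1}$, which lies over $E_5$. The elliptic curves of section \ref{Ell} then lift to curves of higher genus.
\end{rem}

\section{Kodaira dimension}\label{Kod}

In this section we express the canonical class of $X$ as a pull-back from $Y$ and read off its positivity. For a real number $\beta$, put
\[
B_\beta=H-\beta E_5-\frac\beta4\left(E_1+E_2+E_3+E_4\right).
\]

\begin{pro}\label{can}
We have $K_X+(1-\beta)D=\varphi^*B_\beta$. In particular, $K_X=\varphi^*B_1$.
\end{pro}

\begin{proof}
On $Y$ we have $K_Y=-4H+2\sum_{a=1}^5E_a$ and $\sum\widetilde\Delta_{ab}=10H-6\sum_{a=1}^5E_a$. By Proposition \ref{ram} and the Hurwitz formula,
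\[
K_X=\varphi^*\Big(K_Y+\frac12\sum\widetilde\Delta_{ab}+\frac34\sum_{j=1}^4E_j\Big)=\varphi^*\Big(H-E_5-\frac14\sum_{j=1}^4E_j\Big).
\]
The same proposition gives $D=\varphi^*\big(E_5+\frac14\sum_{j=1}^4E_j\big)$.
\end{proof}

\begin{thm}\label{kappa}
The Kodaira dimension of $U$ is two.
\end{thm}

\begin{proof}
The singularities in Proposition \ref{sing} are terminal. So the Kodaira dimension of a resolution of $X$ equals the Iitaka dimension of $K_X$. The Iitaka dimension is unchanged by finite surjective pull-back \cite[Theorem 5.13]{Ue}. By Proposition \ref{can}, it remains to show that $B_1$ has Iitaka dimension two.

A section of $4mB_1$ is a form of degree $4m$ on $\PP^3$ with multiplicity at least $4m$ at $p_5$ and at least $m$ at $p_1,\dots,p_4$. The first condition says that the form is pulled back from $\PP^2$ by the projection from $p_5$. The other conditions then say that the resulting plane curve has multiplicity at least $m$ at $q_1,\dots,q_4$.

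Let $\Sigma$ be the del Pezzo surface obtained by blowing up these four points. Let $h$ be the class of a line and $\epsilon_1,\dots,\epsilon_4$ the exceptional curves. We have shown that
\[
H^0(Y,4mB_1)\cong H^0\Big(\Sigma,m\Big(4h-\sum\epsilon_j\Big)\Big)=H^0\big(\Sigma,m(h-K_\Sigma)\big).
\]
The divisor $h-K_\Sigma$ is ample, so the dimension of this space grows like $m^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cong}]
The group $\Theta$ has finite index in the lattice $\mathrm U(M)$, and it acts freely on $\B^3$ by Proposition \ref{free}. Its image in $\PU(3,1)$ contains $\Gamma_k$, so $U$ is a finite cover of $\Theta\backslash\B^3$. By Theorem \ref{kappa}, the Kodaira dimension of $\Theta\backslash\B^3$ is at most two.
\end{proof}

\begin{pro}\label{range}
Let $\beta>0$. The class $K_X+(1-\beta)D$ is ample if and only if $\beta<\frac45$, and it is big if and only if $\beta<1$. Moreover, $K_X$ is not nef and $K_X^3=-\frac1{16}\deg\varphi$.
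\end{pro}

\begin{proof}
Since $\varphi$ is finite, we may work with $B_\beta$. The strict transform $\ell$ of the line $\overline{p_1p_5}$ satisfies
\[
B_\beta\cdot\ell=1-\frac54\beta.
\]
So $B_\beta$ is not ample for $\beta\geqslant\frac45$, and $B_1$ is not nef. On the other hand,
\[
5B_{4/5}=\Big(2H-\sum_{a=1}^5E_a\Big)+3(H-E_5).
\]
Both summands are base point free. The first defines the morphism onto the Segre cubic \cite[\S9.4.4]{Dol}, and $H-E_5$ defines $\psi$. Thus $B_{4/5}$ is nef. Since $B_\beta$ is ample for small $\beta>0$, it is ample for all $\beta\in(0,\frac45)$ by convexity.

By the proof of Theorem \ref{kappa}, $B_1$ is $\Q$-effective and not big. Hence $B_\beta=(1-\beta)H+\beta B_1$ is big for $\beta<1$. For $\beta\geqslant1$ the class $B_1-B_\beta$ is effective, so $B_\beta$ is not big. Finally, $B_1^3=1-1-\frac4{64}=-\frac1{16}$.
\end{proof}

\section{The elliptic fibration and rational points}\label{Ell}

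It remains to describe the fibration of $X$ induced by $\psi$. Let
\[
X\xrightarrow{\ f\ }A\longrightarrow\PP^2
\]
be the Stein factorization of $\psi\circ\varphi$.

\begin{pro}\label{base}
The surface $A$ is abelian, and every boundary component over $E_5$ is \'etale over $A$.
\end{pro}

\begin{proof}
Since $\rho(\Gamma_k)\subset kL$, the restriction of $\psi\circ\varphi$ to $\varphi^{-1}(P^{\reg})$ lifts to the abelian surface $S_k=\C^2/kL$. The variety $X$ is normal and $S_k\to\PP^2$ is finite, so the lift extends to a morphism $X\to S_k$. It factors through a finite morphism $A\to S_k$.

Let $D_5$ be a boundary component over $E_5$. It is an abelian surface by Proposition \ref{sing}, and it is finite over $\PP^2$. Thus $D_5\to A\to S_k$ are finite surjective morphisms. Their composite is a finite surjective morphism of abelian surfaces, so it is \'etale. Since $A$ is normal, both factors are \'etale, and $A$ is abelian.
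\end{proof}

\begin{pro}\label{fibre}
The general fibre $F$ of $f$, lying over $[x_1:\dots:x_4]\in\PP^2$, is an unramified cover of the elliptic curve
\begin{equation}\label{legendre}
C:\quad y^2=(t-x_1)(t-x_2)(t-x_3)(t-x_4).
\end{equation}
The set $F\cap D$ is the preimage of the two points $\infty_\pm$ of $C$ over $t=\infty$. In particular, $f$ is not isotrivial.
\end{pro}

\begin{proof}
The general fibre of $\psi$ is a projective line with coordinate $t=x_5$. It meets $\widetilde\Delta_{a5}$ transversally at $t=x_a$ for $a\leqslant4$, and it meets $E_5$ at $t=\infty$. It misses the other divisors $\widetilde\Delta_{ab}$ and $E_j$. By Proposition \ref{ram}, $F$ is a Galois cover of this line, branched with index two at $x_1,\dots,x_4$ and nowhere else. The Riemann-Hurwitz formula shows that $F$ has genus one.

The Galois group is generated by the inertia involutions. Each has a fixed point, so it has the form $z\mapsto c-z$. The translations therefore form a subgroup of index two. The quotient of $F$ by this subgroup is the double cover of the line branched at $x_1,\dots,x_4$, which is $C$. Since the isogeny class of $C$ varies with $x_1,\dots,x_4$, the fibration is not isotrivial.
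\end{proof}

\begin{proof}[Proof of Corollary \ref{dense}]
The Kobayashi pseudodistance of $X$ vanishes on every general fibre $F$ and on the abelian surface $D_5$, which meets every fibre. It thus vanishes on a dense open subset of $X$, and everywhere by continuity.

The variety $X$ is a finite cover of $Y$ branched along divisors defined over $\Q$. Hence $X$, $D$ and $f$ are defined over $\overline\Q$. By Proposition \ref{base}, there is an isogeny $A'\to A$ such that the preimage of $\varphi^{-1}(E_5)$ in $X'=X\times_AA'$ is a union of sections of $X'\to A'$.

As $x_1,\dots,x_4$ vary, the pair $(C,\infty_+)$, with a ramification point as origin, runs through all elliptic curves with a point which is not $2$-torsion. So $\infty_+-\infty_-$ has infinite order on a very general $C$. By Proposition \ref{fibre}, two of the above sections, say $s_0$ and $s_1$, have a difference of infinite order on the generic fibre. The rational sections
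\[
s_0+m(s_1-s_0),\qquad m\in\Z,
\]
are then distinct, and their union is Zariski dense in $X'$.

Every abelian variety over $\overline\Q$ has a Zariski dense set of points over some number field (see \cite{HT}). Choose a number field over which all the above data are defined and over which the points of $A'$ are dense. Each rational section is birational to $A'$ over this field, so its rational points are dense in it. The rational points are therefore dense in $X'$, and hence in $X$ and in $U$.
\end{proof}

Theorem \ref{main} now follows. The covolumes tend to infinity by \eqref{vol}, and the Kodaira dimension is given by Theorem \ref{kappa}. The first property is Proposition \ref{sing}, the second and third are Proposition \ref{range}, and the fourth is contained in Propositions \ref{base} and \ref{fibre}.

\end{document}
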